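\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\newcommand{\rmd}{{\rm d}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\sj}{\mathsf j}
\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Ohm's law for the random Lorentz gas]{Ohm's law and the Einstein relation for the random Lorentz gas}
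\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we derive Ohm's law for a deterministic particle in a frozen disordered medium. The particle moves in a planar finite-horizon Lorentz gas with independent random cells, under a small constant field $E$ and a Gaussian thermostat. We prove that it has a nonrandom asymptotic velocity $J(E)$ and that $J(E)=\frac12\Sigma E+o(|E|)$, where $\Sigma$ is the positive definite covariance matrix in the quenched invariance principle at zero field. Neither the disorder nor the density of scatterers is assumed to be small. The main tool is a Poincar\'e inequality, valid for every configuration, which controls averages on unstable curves by martingale increments. The results apply, for instance, to randomly displaced lattices of discs and to periodic gases with random impurities.
\end{abstract}

\maketitle

\section{Introduction}

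In this paper, we study transport in a random dynamical system whose randomness is frozen in space. A random Lorentz gas is a random family of disjoint convex scatterers in the plane. A point particle of unit speed is reflected elastically at the scatterers, and between collisions it obeys
\begin{equation}\label{motion}
\dot q=v,\qquad \dot v=E-(E\cdot v)v .
\end{equation}
Here $E\in\R^2$ is a constant electric field, and the last term, the Gaussian thermostat, keeps $|v|=1$. The model goes back to Lorentz's theory of conduction in metals. One expects that for $E=0$ the particle diffuses with some covariance matrix $\Sigma$, and that for small $E\ne0$ it acquires a steady velocity
\begin{equation}\label{ohm}
J(E)=\tfrac12\Sigma E+o(|E|).
\end{equation}
The linear response in \eqref{ohm} is Ohm's law, and the value of the coefficient is the Einstein relation.

For periodic configurations with finite horizon, both predictions are theorems. Diffusion was proved by Bunimovich and Sinai \cite{BS81}, and \eqref{ohm} by Chernov, Eyink, Lebowitz and Sinai \cite{CELS93}; see also \cite{C01,C08}. These proofs pass to a billiard on a torus and use its rapid mixing.

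Much is also known when the randomness is in time, that is, when the maps to be composed are selected by an external driving system. Stenlund, Young and Zhang \cite{SYZ13} proved loss of memory for billiards with moving scatterers. Quenched invariance principles were obtained for random expanding maps in \cite{DFGV18} and for random Young towers in \cite{Su23}. Liu, Saussol, Vaienti and Wang \cite{LSVW25}, whose work is our starting point, treated towers over an ergodic base by martingale-coboundary decompositions and obtained a Wasserstein rate; see \cite{FW26} for later developments. In \cite{LSVW25} the coboundary is a series which converges by a hypothesis on quenched decay of correlations.

When the randomness is in space, the particle selects its own sequence of maps and meets the same scatterers repeatedly. No such decay of correlations is available, and far less is known; see the survey \cite[Section~5.6.3]{DL26}. Lenci \cite{L03,L06} developed the hyperbolic theory of aperiodic gases and showed that recurrence implies ergodicity, and K-mixing is studied in \cite{CL26}. Brownian limits were obtained for local perturbations of a periodic gas \cite{DSV09}, and in a regime where the volume fraction of the scatterers vanishes as time grows \cite{LT20}. Related models are treated in \cite{AL20,DL23,DK20}. The Einstein relation in a disordered medium has been proved for \emph{stochastic} dynamics: on the time scale $|E|^{-2}$ by Lebowitz and Rost \cite{LR94}, and for the steady velocity of reversible diffusions and conductance models in \cite{GMP12,GGN17}.

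In the present paper, we prove that the steady velocity exists and satisfies \eqref{ohm} for finite-horizon gases with independent cells (Theorem~\ref{main}). To our knowledge, this is the first derivation of Ohm's law for a deterministic particle in a disordered medium of fixed density. The statement presupposes a diffusion matrix, so we also prove the quenched invariance principle at zero field (Theorem~\ref{qip}).

Our substitute for decay of correlations is Proposition~\ref{key}. Let $u$ be constant on stable manifolds, and let $U$ be its average on unstable manifolds. We show that the spatial oscillation of $U$ is controlled by the increments $U\circ T-U$ under the collision map. Together with time reversibility, this allows us to treat the resolvent equation of the billiard as a uniformly elliptic equation in divergence form. Several ideas used after that point are classical: correctors \cite{KV86}, in the form used for walks with bounded cycles \cite{DK08}, hole filling \cite{W71}, Minty's monotonicity trick \cite{M62}, and the passage from H\"older continuity to a near-diagonal lower bound for a symmetric kernel. As in \cite{GMP12}, we renormalize at the length $1/|E|$. The Girsanov transform used there has no counterpart here, and we do not use regeneration times.

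The paper has the following structure. Section~2 describes the model and the billiard estimates that we quote. Section~3 contains the main results. In Section~4, we prove the Poincar\'e inequality, and in Section~5 we deduce estimates which hold for every configuration. The main results are proved in Section~6, and Section~7 gives examples.

We use the following conventions.\\
(1) $C$ denotes constants which may change between occurrences. Unless a subscript indicates otherwise, they depend only on the constant $C_*$ of Section~2, on the lattice $\Gamma$, and on parameters already fixed.\\
(2) $\eps=|E|$ is always smaller than a constant $\eps_0$ depending only on $C_*$, and $\hat E=E/\eps$.\\
(3) $\nu(F)$ means $\int F\,\rmd\nu$, and $|W|$ is the length of a curve $W$.\\
(4) $\P$ and $\E$ refer to the configuration; $\bP$ and $\bE$ refer to an orbit with a specified random initial condition.

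\section{The setup}

\subsection{Random Lorentz gases}
Fix $C_*\ge1$. A \emph{table} is a family $\{B_i\}$ of convex bodies in $\R^2$ with the following properties.\\
(P1) {\bf Dispersion:} The curvature of $\partial B_i$ is at least $1/C_*$ and, as a function of arclength, has $C^{1+\rm Lip}$ norm at most $C_*$.\\
(P2) {\bf Separation:} ${\rm dist}(B_i,B_j)\ge1/C_*$ for $i\neq j$.\\
(P3) {\bf Finite horizon:} Every segment of length $C_*$ contains the centre of a disc of radius $1/C_*$ which lies in some $B_i$.

Let $\Gamma\subset\R^2$ be a lattice acting ergodically on a probability space $(\Omega,\P)$ by measure-preserving maps. An \emph{ergodic Lorentz gas} is a measurable assignment of a table to each $\omega\in\Omega$ under which the action becomes translation. It has \emph{independent cells} if $\omega=(\omega_z)_{z\in\Gamma}$ consists of i.i.d.\ labels in a standard Borel space, the action is the shift, and the scatterers meeting any unit disc are determined by the labels within a fixed distance of that disc.

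Fix a table. Let $M_i=\partial B_i\times[-\frac\pi2,\frac\pi2]$ be the set of outgoing unit vectors at $B_i$, with the usual coordinates $(r,\varphi)$. Let $M=\bigsqcup_iM_i$, let $T:M\to M$ be the collision map of \eqref{motion}, and let $\tau$ be the flight time. The vector field \eqref{motion} has divergence $-E\cdot v$ on $\R^2\times S^1$, so it preserves $e^{E\cdot q}\rmd q\,\rmd v$. Hence $T$ preserves the infinite measure
\[
\rmd\mu=e^{E\cdot q}\cos\varphi\,\rmd r\,\rmd\varphi .
\]
We write $\mu_i$ for its normalized restriction to $M_i$. The involution $\varphi\mapsto-\varphi$ conjugates $T$ to $T^{-1}$, so that
\begin{equation}\label{sym}
\mu(M_i\cap T^{-n}M_j)=\mu(M_j\cap T^{-n}M_i).
\end{equation}

A \emph{site function} $a=(a_i)$ is a function which is constant on each $M_i$. An example is the centroid $c=(c_i)$ of the scatterer. We put
\[
DF=F\circ T-F,\qquad \Delta=Dc .
\]
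Fix $L$ such that $|\Delta|\le L$ and every disc of radius $L/10$ contains a centroid. We write $i\sim j$ if $|c_i-c_j|\le L$; this defines a connected graph of bounded degree. Set $\nabla a(i,j)=a_j-a_i$ and $|\nabla a|_i=\max_{j\sim i}|a_j-a_i|$. Normalizing the translates to the centroids of a fixed bump function of radius $L/4$ gives a partition of unity. With it we interpolate a site function $a$ to a smooth function $\bar a$ on $\R^2$ such that
\begin{equation}\label{interp}
|\bar a(y)-a_i|+|\nabla\bar a(y)|\le C|\nabla a|_i\qquad\text{for }|y-c_i|\le L/4 .
\end{equation}

\subsection{Preliminaries}
The lines $|\varphi|=\frac\pi2-k^{-2}$, $k\ge k_0$, divide $M$ into homogeneity strips. A curve is \emph{homogeneous} if it lies in one strip. Let $\mathcal S$ be the union of these lines, $\partial M$ and $T^{-1}\partial M$, and let $\sd(x)=\min\{1,{\rm dist}(x,\mathcal S)\}$. A curve is \emph{unstable} if its slope lies in a suitable fixed compact subinterval of $(0,\infty)$, and \emph{stable} if its time reversal is unstable. The stable manifold $W^s(x)$ is the maximal open curve through $x$ whose forward images are all homogeneous stable curves. The unstable manifold $W^u(x)$ is defined by reversing time. Each unstable manifold carries its u-SRB probability density \cite[Section~5.2]{CM06}.

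Let $\ell$ be a probability measure on a homogeneous unstable curve $W$. The maximal arcs of $W$ on which $T,\dots,T^n$ are smooth with homogeneous images generate a $\sigma$-algebra $\cF_n$. Restrict $\ell$ to the arc containing $x$, normalize, and push forward by $T^n$. The result is the \emph{descendant} $\ell_n=\ell_n(x)$, carried by a curve $W_n$. Under $\ell$, the sequence $(\ell_n)$ is a Markov chain. By a \emph{standard pair} we mean an unstable manifold with its u-SRB density, a homogeneous straight segment of a fixed unstable slope with normalized length, or a descendant of one of these. We put
\[
V(\ell)=1+|W|^{-1/4},\qquad V_n=V(\ell_n).
\]

\begin{prop}\label{std}
There are $\Lambda>1$ and $\theta\in(0,1)$ such that the following hold for all tables and all $|E|\le\eps_0$.\\
{\rm(i)} If $T^n$ is smooth on an unstable curve $W$, then $T^nW$ is unstable and $|T^nW|\ge C^{-1}\Lambda^n|W|$. The set $M_i\cap T^{-1}\partial M$ lies in at most $C$ stable curves.\\
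{\rm(ii)} The logarithm of the density of a standard pair is $\frac13$-H\"older with constant $C$, and $\ell(|W_n|^{-1})\le C(\theta^n|W|^{-1}+1)$.\\
{\rm(iii)} $W^s(x)$ extends at least $C^{-1}\rho(x)$ on both sides of $x$, where $\rho(x)=\inf_{n\ge0}\Lambda^n\sd(T^nx)$.\\
{\rm(iv)} The holonomy $H$ along stable manifolds between the curves of two standard pairs is absolutely continuous. Its Jacobian satisfies $|\log JH|\le C$, and $\log JH$ varies by at most $C\theta^n$ on each atom of $\cF_n$.\\
{\rm(v)} The unstable manifolds form a measurable partition of $M$ modulo $0$, and the u-SRB measures are the conditional measures of $\mu$. The descendant at $T^nx$ of the pair on $W^u(x)$ is the pair on $W^u(T^nx)$.
\end{prop}

\begin{proof}
These are the standard estimates for dispersing billiards. See \cite[Chapters~4 and~5]{CM06}, in particular Theorem~5.52 for the growth estimate in (ii), Sections~4.12 and~5.5 for (iii), and Theorem~5.42 and Proposition~5.48 for (iv). For small fields see \cite{C01,C08}; locally, \eqref{motion} is in fact conformally equivalent to an ordinary billiard \cite{Wo00}. The proofs follow a curve one collision at a time. They use neither compactness of the table nor recurrence, and their constants depend only on (P1)--(P3). This uniformity is worked out, fields included, in \cite{SYZ13}. For infinite tables see also \cite[Section~3]{L03}.
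\end{proof}

We record some consequences, increasing $\theta$ when necessary. The length of a stable or unstable curve is comparable to the distance between its endpoints. By transversality, there is $C_0\ge1$ such that, for small $t$:
\begin{equation}\label{cross}
\begin{minipage}{0.85\linewidth}
if a stable curve through $x$ and an unstable curve through $y$ extend $C_0t$ on both sides of these points, and $|x-y|\le t$, then they meet within $C_0t$ of $x$ and $y$.
\end{minipage}
\end{equation}
By (i), $|\rho(x)-\rho(y)|\le C|x-y|$ for nearby points of one stable manifold. Also by (i), the set $\{\sd<t\}$ has length at most $Ct$ on any homogeneous unstable curve. With (ii), this gives for every standard pair
\begin{equation}\label{small}
|W\cap\{\sd\circ T^n<t\}|\le Ct,\qquad |W\cap\{\rho<t\}|\le Ct .
\end{equation}
Integrating over straight segments gives $\mu_i(\rho<t)\le Ct$. By (iii) and time reversal, the points within $t$ of an end of their unstable manifold have $\mu_i$-measure at most $Ct$. Dividing by $t$ and letting $t\to0$ yields the first bound below. The second follows from (ii) and Jensen's inequality:
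\begin{equation}\label{growth}
\mu_i(|W^u|^{-1})\le C,\qquad \|V_n\|_{L^2(\ell)}\le C_2(\theta^nV(\ell)+1).
\end{equation}
We write $\Pi F(x)$ for the u-SRB average of $F$ on $W^u(x)$. By (v), $\Pi$ is a conditional expectation for $\mu$, and $\Pi(F\circ T)=\Pi((\Pi F)\circ T)$.

Finally, we need the local ergodicity theorem for infinite tables. It does not assume recurrence.

\begin{prop}\label{hopf}
Let $E=0$. Suppose that a measurable function $F$, restricted to a set of full measure, is constant on every local stable and every local unstable manifold (not necessarily homogeneous). Then $F$ is a.e.\ constant on each $M_i$.
\end{prop}

\begin{proof}
See \cite[Theorem~4.3 and Step~3 in the proof of Lemma~4.5]{L03} and \cite[Theorem~2.4]{L06}.
\end{proof}

\section{Statement of main results}

The first theorem identifies the diffusion matrix.

\begin{thm}\label{qip}
Consider an ergodic Lorentz gas, with $E=0$. There is a nonrandom positive definite matrix $\Sigma$ with the following property. For $\P$-a.e.\ $\omega$ and every absolutely continuous distribution of $(q(0),v(0))$, the process $n^{-1/2}q(nt)$ converges weakly in $C([0,1],\R^2)$ to a Brownian motion with covariance $\Sigma$.
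\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Consider a Lorentz gas with independent cells, and let $\Sigma$ be as in Theorem~\ref{qip}. There is $\eps_0>0$ such that the following hold.\\
$(1)$ For every $0<|E|\le\eps_0$ there is a nonrandom vector $J(E)$, with $E\cdot J(E)>0$, such that
\[
\lim_{t\to\infty}\frac{q(t)}t=J(E)
\]
for $\P$-a.e.\ $\omega$ and Lebesgue-a.e.\ initial condition.\\
$(2)$ $J(E)=\frac12\Sigma E+o(|E|)$ as $E\to0$.
\end{thm}

\begin{rem}
(1) The limit $t\to\infty$ is taken first, at fixed field. If the labels are constant, we recover Ohm's law for the periodic gas \cite{CELS93}.

(2) The estimates of Sections~4 and~5 involve no randomness. In particular, Lemma~\ref{green} shows that in \emph{every} table, almost every orbit moves at positive speed in the direction of a small field.

(3) We obtain no rate for the error in Theorem~\ref{main}(2). Conditions (P2) and (P3) are used throughout, so Poisson configurations are not covered.
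\end{rem}

\section{A Poincar\'e inequality for martingale increments}

A \emph{future function} is a Borel function $u$, defined at all points that have a stable manifold and constant on each such manifold, with $|u|\le C_u(1+|c|)$. By \eqref{small}, it is defined a.e.\ on every standard pair. If $u$ is a future function, then so is $u\circ T$.

Given a future function $u$ and $0\le\lambda\le\frac12$, we put
\begin{gather}
g=u-(1-\lambda)u\circ T,\qquad U=\Pi u,\qquad a_i=\mu_i(u),\qquad \zeta=U-a,\notag\\
\gamma_i=\sup_{M_i}|g|,\qquad \chi_i=\lambda^2\mu_i(U^2)+\gamma_i^2,\notag\\
\se_i=\mu_i(|DU|^2)+\chi_i,\qquad G_i^2=\sum_je^{-2\kappa|c_i-c_j|}\se_j .\label{G}
\end{gather}

\begin{prop}\label{key}
There is $\kappa>0$, depending only on $C_*$, such that for every standard pair $\ell$ in $M_i$,
\[
|\ell(u)-a_i|\le CG_iV(\ell),\qquad |\nabla a|_i\le CG_i .
\]
In particular, by \eqref{growth},
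\begin{equation}\label{key2}
\mu_i(\zeta^2)+|\nabla a|_i^2\le CG_i^2 .
\end{equation}
\end{prop}

In Section~4.1, we compare curves joined by many stable manifolds. In Section~4.2, we obtain a version of the inequality in measure. In Section~4.3, we extend it to all standard pairs.

\subsection{Linked curves}
Fix a large constant $A_0$ and then a small constant $s_0$. Let $0<\delta\le s\le s_0$.

\begin{de}
Two standard pairs are \emph{$(s,\delta)$-linked} if one of their curves contains a set of length at least $\delta$ of points $x$ with the following property. The manifold $W^s(x)$ meets the other curve at a point $y$ with $|x-y|\le s$ and $\rho(x),\rho(y)\ge2A_0s$, and both $x$ and $y$ are at least $2\delta$ from the ends of their curves.
\end{de}

\begin{lem}\label{link}
If $\ell,\ell'$ are $(s,\delta)$-linked, there are functions $\psi,\psi'$ with values in $[0,1]$ such that $\ell(\psi u)=\ell'(\psi'u)$ for all future functions $u$, and
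\[
\ell(\psi)\ge C_{s,\delta}^{-1},\qquad \|\psi-\ell(\psi|\cF_n)\|_{L^2(\ell)}\le C_{s,\delta}\theta^n .
\]
The same bounds hold for $\psi'$ and $\ell'$. The number $\theta<1$ does not depend on $s,\delta$.
\end{lem}

\begin{proof}
Let $\Theta$ vanish on $(-\infty,1]$, equal $1$ on $[2,\infty)$ and be linear in between. Let $\partial(x)$ be the distance from $x$ to the ends of its curve. If $W^s(x)$ joins $x\in W$ to a point $y=Hx\in W'$ with $|x-y|<2s$, put
\[
w(x)=\Theta\Big(\frac{\rho(x)}{A_0s}\Big)\Theta\Big(\frac{\rho(y)}{A_0s}\Big)
\Theta\Big(\frac{\partial(x)}\delta\Big)\Theta\Big(\frac{\partial(y)}\delta\Big)\Theta\Big(3-\frac{|x-y|}s\Big).
\]
Otherwise put $w(x)=0$. The measure $w\sqrt{JH}\,\rmd x$ on $W$ has mass at least $\delta/C$. Its image under $H$ is the measure defined in the same way with the two curves exchanged. Let $\psi,\psi'$ be the densities of these measures with respect to $\ell,\ell'$, divided by a common large constant. By symmetry, it remains to prove the approximation bound for $\psi$.

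Let $Y_k=\{x\in W:\Lambda^n\sd(T^nx)\ge2\text{ for all }n>k\}$. By \eqref{small}, $|W\setminus Y_k|\le C\Lambda^{-k}$. At a point of $Y_k$, and at points of its stable manifold within distance $Cs_0$, the infimum defining $\rho$ may be restricted to $n\le k$. Let $k$ be large in terms of $s,\delta$, and let $x,x'\in Y_k$ lie in one atom of $\cF_{6k}$. We claim that
\begin{equation}\label{wreg}
|w(x)-w(x')|\le C_{s,\delta}\Lambda^{-2k}.
\end{equation}

We may assume $w(x)>0$, and we put $y=Hx$. Since $|T^nx-T^nx'|\le C\Lambda^{n-6k}$ for $n\le 6k$, we have $|\rho(x)-\rho(x')|\le C\Lambda^{-4k}$, so $\rho(x')\ge A_0s/2$. Prolong $W'$ to an unstable curve extending $3C_0s$ on both sides of $y$. By \eqref{cross}, it meets $W^s(x')$ at a point $y'$ within $3C_0s$ of $x'$. Let $I$ be its arc from $y$ to $y'$.

Suppose that $n\le2k$ and $T^n$ is smooth on $I$. Then $T^nI$ is an unstable curve whose endpoints, and hence all of whose points, are within $Cs\Lambda^{-n}$ of $T^nx$. Since $\sd(T^nx)\ge A_0s\Lambda^{-n}$ and $A_0$ is large, $T^nI$ misses $\mathcal S$. By induction, $T^{2k}$ is smooth on $I$ and $|T^{2k}I|\le C\Lambda^{-2k}$. Therefore $\Lambda^n|T^nI|\le C\Lambda^{-2k}$ for $n\le k$. It follows that $y'\in W'$ and $|y-y'|+|\rho(y)-\rho(y')|\le C\Lambda^{-2k}$. This proves \eqref{wreg}.

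By Proposition~\ref{std}(ii) and (iv), the other factors of $\psi$ also vary exponentially little on atoms of $\cF_{6k}$. The lemma follows.
\end{proof}

Identify each $M_i$ with $(\R/\mathbb Z)\times[-\frac\pi2,\frac\pi2]$, using normalized arclength from the rightmost point of $B_i$. Let $\mathcal Q_m$ be the partition of each $M_i$ into $2^m\times2^m$ equal cells.

\begin{lem}\label{links}
{\rm(a)} There is $C_1$ with the following property. For each $m$ there are $s,\delta$, independent of the table and the field, and a set $X_m$ with $\mu_i(X_m)\ge1-C_12^{-m}$ for all $i$, such that the unstable manifolds of any two points of $X_m$ in one cell of $\mathcal Q_m$ are $(s,\delta)$-linked.\\
{\rm(b)} For each $V_0$ there are $s,\delta,\alpha_0>0$ such that, for every standard pair $\ell$ in $M_i$ with $V(\ell)\le V_0$, the points whose unstable manifold is $(s,\delta)$-linked to $\ell$ have $\mu_i$-measure at least $3\alpha_0$.
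\end{lem}

\begin{proof}
(a) Let $\delta=C2^{-m}$ bound the diameter of the cells, and let $s=2C_0\delta$. If $s>s_0$, take $X_m=\emptyset$. Otherwise let $X_m$ consist of the points $y$ such that $W^u(y)$ extends $2s$ on both sides of $y$, and at least half of its arc of radius $\delta$ about $y$ lies in $\{\rho\ge3A_0s\}$. By \eqref{small} and Markov's inequality, the complement of $X_m$ has length at most $Cs$ on each unstable manifold. By \eqref{growth}, it has $\mu_i$-measure at most $Cs$. The linking follows from \eqref{cross} with $t=2\delta$.

(b) Let $s$ be small in terms of $V_0$, and put $t=s/(2C_0)$. By \eqref{small}, the middle third of $W$ contains an arc of length $t$, half of which lies in $\{\rho\ge3A_0s\}$. Let $X$ be the union of the stable arcs of radius $s$ about the points of this half. These arcs cross all straight segments of the fixed slope, of radius $s$, centred within $t$ of the midpoint of the arc. Also $\cos\varphi\ge s$ on $X$. By Proposition~\ref{std}(iv) and Fubini's theorem, $\mu_i(X)\ge4\alpha_0$ for some $\alpha_0>0$ depending only on $V_0$. By \eqref{growth}, the points $y\in X$ with $|X\cap W^u(y)|<5\delta$ have measure at most $C\delta$, which is less than $\alpha_0$ for small $\delta$. The other points of $X$ have the required property.
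\end{proof}

\subsection{An inequality in measure}

\begin{lem}\label{rigid}
For every $\alpha_0>0$ there is $N$ with the following property. Let $|E|\le1/N$ and $t>0$. Let $U$ be a measurable function on $M$, with median $b$ under $\mu_i$. Suppose that whenever $|c_j-c_i|\le N$:\\
{\rm(a)} $\mu_j(|DU|>t)\le1/N$;\\
{\rm(b)} for $1\le m\le N$ there is a $\mathcal Q_m$-measurable $U_m$ with $\mu_j(|U-U_m|>t)\le2C_12^{-m}$.\\
Then $\mu_j(|U-b|>Nt)\le\alpha_0$ for all $j\sim i$, including $j=i$.
\end{lem}

\begin{proof}
Suppose that there is a counterexample for every $N$, translated so that $c_i=0$. By (P1)--(P3), along a subsequence the tables converge locally in $C^3$ to a table. We use it to label the scatterers. The collision maps converge a.e.\ to its zero-field map $T$. Let $F_N$ be $(U-b)/(Nt)$, truncated to $[-1,1]$. By (b), $F_N$ is within $C2^{-m}+1/N$ of a $\mathcal Q_m$-measurable function in $L^1(\mu_j)$. Hence a subsequence converges in every $L^1(\mu_j)$ to some $F$, and there are $\mathcal Q_m$-measurable $F^{(m)}$ with
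\[
\mu_j(|F-F^{(m)}|)\le C2^{-m}\qquad\text{for all }j,m .
\]
The collision maps preserve measures which are locally uniformly comparable. Approximating $F$ by continuous functions, we therefore obtain $F\circ T=F$ from (a).

Let $m(n)=\lceil\sqrt{|n|}\,\rceil$. Since $T^nM_j$ meets at most $Cn^2$ scatterers, the Borel--Cantelli lemma shows that for a.e.\ $x$ and all large $|n|$,
\[
|F(x)-F^{(m(n))}(T^nx)|\le2^{-m(n)/2},
\]
and $T^nx$ is at least $4^{-m(n)}$ from the boundary of its cell in $\mathcal Q_{m(n)}$. Two such points on one local stable or unstable manifold approach each other exponentially in one direction of time. They eventually lie in the same cells, so $F$ takes the same value at both. By Proposition~\ref{hopf}, $F$ is a site function.

A generic segment between two scatterers crosses finitely many scatterers, all transversally, and consecutive ones are joined by a set of flights of positive measure. So the invariant function $F$ is constant. The constant is $0$, because $0$ is a median of each $F_N$. But $|F_N|=1$ on a set of measure greater than $\alpha_0$ in some $M_j$ with $j\sim i$. This is a contradiction.
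\end{proof}

\subsection{Proof of Proposition~\ref{key}}
We replace $G_i$ by $G_i+t_0e^{\kappa|c_i|}$, and let $t_0\downarrow0$ at the end. Then $G$ dominates a multiple of $1+|c|$, and
\[
\se_j^{1/2}\le G_j\le e^{\kappa|c_i-c_j|}G_i .
\]
The constants below are uniform for small $\kappa$, which is chosen last. It suffices to prove the two bounds with $a_i$ redefined as a median of $U$ under $\mu_i$. Indeed, integrating the first bound then shows that mean and median differ by at most $CG_i$. Note that $\lambda|a_i|\le CG_i$.

For a standard pair $\ell$, let $u_n=\ell(u|\cF_n)$. Iterating the definition of $g$ gives
\begin{equation}\label{un}
|u_n-(1-\lambda)^n\ell_n(u)|\le\sum_{k<n}\gamma\circ T^k .
\end{equation}
If $\psi$ is a weight from Lemma~\ref{link}, orthogonality of martingale increments gives
\begin{equation}\label{expand}
|\ell(\psi(u-u_n))|=\Big|\sum_{k\ge n}\ell\big((\psi-\ell(\psi|\cF_k))(u_{k+1}-u_k)\big)\Big|
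\le C_{s,\delta}\sum_{k\ge n}\theta^k\|u_{k+1}-u_k\|_{L^2(\ell)} .
\end{equation}

{\bf Step 1. The estimate in measure.} Put
\[
\mathcal D=\sum_{k\ge0}\theta^k\Big(\Pi\big[(|DU|+\lambda|U|+\gamma)^2\circ T^k\big]\Big)^{1/2}.
\]
By invariance of $\mu$,
\[
\|\mathcal D\|_{L^2(\mu_i)}\le C\sum_k(k+1)\theta^ke^{(\kappa+\eps)Lk}G_i\le CG_i .
\]
If $\ell$ is the pair on $W^u(x)$, then $\ell_k(u)=U\circ T^k$. So \eqref{un} and \eqref{expand} give
\begin{equation}\label{onW}
|\ell(\psi u)-\ell(\psi)U(x)|\le C_{s,\delta}\mathcal D(x).
\end{equation}
Consequently $|U(x)-U(y)|\le C_{s,\delta}(\mathcal D(x)+\mathcal D(y))$ whenever $W^u(x)$ and $W^u(y)$ are $(s,\delta)$-linked.

Let $V_0=4C_2$, take $\alpha_0$ from Lemma~\ref{links}(b), and then $N$ from Lemma~\ref{rigid}. By Lemma~\ref{links}(a) and Chebyshev's inequality, the hypotheses of Lemma~\ref{rigid} hold with $t=CG_i$. Thus $\mu_j(|U-a_i|>CG_i)\le\alpha_0\le\frac13$ for $j\sim i$. In particular, $|\nabla a|_i\le CG_i$.

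Now let $\ell$ be a standard pair in $M_i$ with $V(\ell)\le V_0$. By Lemma~\ref{links}(b), it is linked to some $W^u(y)$ with $|U(y)-a_i|+\mathcal D(y)\le CG_i$. Applying \eqref{onW} on $W^u(y)$, we see that the weight $\psi$ on $\ell$ satisfies
\begin{equation}\label{minor}
|\ell(\psi(u-a_i))|\le CG_i,\qquad \ell(\psi)\ge\eta,
\end{equation}
where $\eta>0$ is a constant.

{\bf Step 2. All standard pairs.} We use a weighted norm, as in the proof of Harris' theorem in \cite{HM11}. Choose $\beta>0$ with $\beta C_2(V_0+1)=\eta/4$, and put
\[
S=\sup_i\ \sup_{\ell\text{ in }M_i}\frac{|\ell(u)-a_i|}{G_i(1+\beta V(\ell))}<\infty .
\]
By \eqref{un} and the bound on $\nabla a$,
\begin{equation}\label{unS}
|u_n-a_i|\le e^{\kappa Ln}G_i\big(S(1+\beta V_n)+Cn\big).
\end{equation}
Take $n$ with $C_2\theta^n\le\frac14$. If $V(\ell)\ge V_0$, then $\ell(V_n)\le V(\ell)/2$, so
\[
|\ell(u)-a_i|\le e^{\kappa Ln}G_i\Big(\frac{1+\beta V_0/2}{1+\beta V_0}\,S(1+\beta V(\ell))+Cn\Big).
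\]
If $V(\ell)\le V_0$, write
\[
\ell(u)-a_i=\ell(\psi(u-a_i))+\ell((1-\psi)(u_n-a_i))-\ell(\psi(u-u_n)).
\]
The first term is bounded by \eqref{minor}. By \eqref{unS}, the second is at most $e^{\kappa Ln}G_i((1-\frac34\eta)S+Cn)$ in absolute value. By \eqref{expand} and \eqref{unS}, the third is at most $CG_i(\theta^{n/2}S+1)$, provided $e^{\kappa L}\le\theta^{-1/2}$. Fix $n$ so large that $C\theta^{n/2}\le\eta/4$, and then take $\kappa$ small. The two cases give $S\le\theta'S+C$ with a constant $\theta'<1$. Hence $S\le C$. \qed

\section{Auxiliary lemmas}

In this section the table is arbitrary. With the notation of Section~4, we have
\begin{equation}\label{eq}
\Pi DU=\lambda'U-h,\qquad\text{where }\lambda'=\frac\lambda{1-\lambda},\quad h=\frac{\Pi g}{1-\lambda}.
\end{equation}
The first two lemmas will also be applied to a limit of such functions. In them we assume only that $U=\Pi U=a+\zeta$ satisfies \eqref{key2}, where $a$ is a site function and $G$ is defined by \eqref{G} with some numbers $\chi_j\ge0$.

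\begin{lem}\label{energy}
Let $b\in\R$, and let $\eta\ge0$ be a site function such that $(\eta+|\nabla\eta|)((U-b)^2+G^2)$ is $\mu$-integrable. Then
\[
\int\eta|DU|^2\rmd\mu+2\int\eta(U-b)\,\Pi DU\,\rmd\mu\le C\sum_je^{E\cdot c_j}|\nabla\eta|_j\big(|a_j-b|+G_j\big)G_j .
\]
\end{lem}

\begin{proof}
We may take $b=0$. The left side is $\int\eta D(U^2)\,\rmd\mu$, which equals $-\int D\eta\,U^2\circ T\,\rmd\mu$ by invariance. Write $U^2=a^2+2a\zeta+\zeta^2$. The last two terms are bounded directly by \eqref{key2}. For the first, \eqref{sym} gives $\int D\eta\,a^2\circ T\,\rmd\mu=\frac12\int D\eta\,D(a^2)\,\rmd\mu$, and \eqref{key2} applies again.
\end{proof}

From now on, $K$ is a fixed, sufficiently large constant, $R$ is large in terms of $K$, and $\eps\le1/R$.

\begin{lem}\label{holder}
There is $\alpha\in(0,1)$ with the following property. Suppose that $\Pi DU=\lambda'U-h$ with $0\le\lambda'\le2KR^{-2}$, and that for some $z\in\R^2$,
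\[
\sum_{|c_j-z|\le2R}\big(G_j^2+R^{-2}a_j^2+R^2\mu_j(h^2)\big)+R^2\max_{|c_j-z|\le2R}\chi_j\le A^2 .
\]
Then for $c_i,c_j$ within distance $R$ of $z$,
\[
|a_i|\le CA,\qquad G_i\le CAR^{-\alpha},\qquad |a_i-a_j|\le CA(|c_i-c_j|/R)^\alpha .
\]
\end{lem}

\begin{proof}
Take $z=0$, so that $e^{E\cdot c_j}$ is comparable to $1$ on the region considered. Let $|y|\le R$ and $\log^2R\le r\le R/10$, and put $\mathcal E(r)=\sum_{|c_j-y|\le r}\se_j$.

For $|c_j-y|\le5r$, the terms of $G_j^2$ with $|c_k-c_j|\ge r$ sum to at most $Ce^{-2\kappa r}A^2$. Indeed, each is at most $Ce^{-2\kappa r}$ times the corresponding term of $G_{j'}^2$, where $c_{j'}$ is close to the point of $[c_j,c_k]$ at distance $r$ from $c_j$. After summation over $j$, these terms contribute at most $A^2/R$.

Apply Lemma~\ref{energy} with a $1/r$-Lipschitz cutoff $\eta$ which is $1$ on $B(y,3r)$ and $0$ outside $B(y,4r)$. Let $b$ be the mean of $\bar a$ on the annulus $\frac52r\le|\cdot-y|\le\frac92r$. By \eqref{interp} and the Poincar\'e inequality on that annulus, the right side is at most
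\[
C\sum_{2r<|c_j-y|\le5r}G_j^2\le C(\mathcal E(6r)-\mathcal E(r))+CA^2/R .
\]
In the plane, the means of $\bar a$ on two nested discs of comparable radii differ by at most $C\|\nabla\bar a\|_{L^2}$, the norm being taken on the larger disc. Hence $|b|\le CA\log(R/r)$. The Poincar\'e inequality also gives $\int\eta(U-b)^2\rmd\mu\le Cr^2A^2$. Since $-(U-b)U\le b^2/4$, we obtain
\[
-\int\eta(U-b)(\lambda'U-h)\,\rmd\mu\le CA^2\frac{r^2}{R^2}\log^2\frac Rr+CA^2\frac rR\le CA^2\frac rR .
\]
Adding the terms $\chi_j$, we get $\mathcal E(r)\le C(\mathcal E(6r)-\mathcal E(r))+CA^2r/R$, that is,
\[
\mathcal E(r)\le\tfrac C{C+1}\,\mathcal E(6r)+A^2r/R .
\]
Iteration gives $\mathcal E(r)\le CA^2(r/R)^{4\alpha}$ for some $\alpha\le\frac18$. The same bound follows for $\sum_{|c_j-y|\le r}G_j^2$. So the means of $\bar a$ on nested discs of radii comparable to $r$ differ by at most $CA(r/R)^{2\alpha}$. On a disc of radius $\log^2R$, both $G_j$ and the oscillation of $\bar a$ are at most $CAR^{-\alpha}$. Summing over dyadic radii proves the lemma.
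\end{proof}

\begin{lem}\label{weighted}
Let $u$ be a future function, let $\phi:\R^2\to\R$ be $s$-Lipschitz, and put $w_j=e^{E\cdot c_j+\phi(c_j)}$. Set
\[
X^2=\sum_jw_jG_j^2,\quad Y^2=\sum_jw_j\mu_j(U^2),\quad F_2^2=\sum_jw_j\mu_j(g^2),\quad F_\infty^2=\sum_jw_j\gamma_j^2 .
\]
If $s,\lambda$ are small and $Y,F_\infty<\infty$, then $X^2+\lambda Y^2\le C(YF_2+F_\infty^2+sXY)$, with $C$ independent of $K$.
\end{lem}

\begin{proof}
If $s+\eps\le\kappa$, then $X^2\le C\sum_jw_j\se_j<\infty$. By \eqref{eq} and Lemma~\ref{energy} with $\eta=e^{\phi(c)}$ and $b=0$,
\[
\sum_jw_j\mu_j(|DU|^2)+\lambda Y^2\le C(YF_2+sXY+sX^2).
\]
Add $\sum_jw_j\chi_j=\lambda^2Y^2+F_\infty^2$, and absorb the terms $sX^2$ and $\lambda^2Y^2$.
\end{proof}

Let $\lambda=KR^{-2}$, and define
\[
\cR f=\lambda\sum_{n\ge0}(1-\lambda)^nf\circ T^n .
\]
Thus $\cR f$ is the mean of $f\circ T^{\cN}$ over an independent geometric time $\cN$. For $u=\cR f$ we have $g=\lambda f$.

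\begin{lem}\label{res}
Let $f$ be a future function and $u=\cR f$. Let $z\in\R^2$, $w_j=e^{-2|c_j-z|/R}$ and $A^2=R^{-2}\sum_jw_j\sup_{M_j}f^2$. Then
\begin{equation}\label{resL2}
\sum_jw_jG_j^2\le CA^2,\qquad \sum_jw_j\mu_j(U^2)\le C\sum_jw_j\mu_j(f^2)+CA^2 .
\end{equation}
Moreover, for $c_i,c_j$ within distance $R$ of $z$ and every standard pair $\ell$ in $M_i$,
\begin{equation}\label{resH}
|a_i|\le CA,\qquad|a_i-a_j|\le CA(|c_i-c_j|/R)^\alpha,\qquad|\ell(u)-a_i|\le CAR^{-\alpha}V(\ell).
\end{equation}
\end{lem}

\begin{proof}
Use Lemma~\ref{weighted} with $\phi(y)=-E\cdot y-2|y-z|/R$ and $s=3/R$. Since $K$ is large, the term $sXY$ can be absorbed. This gives $X^2+\lambda Y^2\le C(F_2^2/\lambda+F_\infty^2)$, and hence \eqref{resL2}. The hypotheses of Lemma~\ref{holder} now hold with a constant multiple of $A$. That lemma and Proposition~\ref{key} give \eqref{resH}.
\end{proof}

Note that $A\le C$ if $|f|\le1$, and $A\le CR$ if $|f|\le|c-z|$. In the rest of this section, $E\ne0$ and $R=1/\eps$. We tile the plane by \emph{squares} of side $R$, and write $c(n)=c\circ T^n$.

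\begin{lem}\label{exit}
Let $s\ge1$ and $\sigma=\min\{n:|c(n)-c(0)|\ge sR\}$. For an orbit started from $\mu_i$,
\begin{equation}\label{loc}
\bP(\sigma\le\cN)\le C/s,\qquad \bE|c(\cN)-c(\cN\wedge\sigma)|\le CRs^{-1/2}.
\end{equation}
The expected number of squares visited before time $n$ is at most $C(1+n/R^2)$.
\end{lem}

\begin{proof}
First start from a standard pair $\ell$, and write $V=V(\ell)$. Lemma~\ref{res} with $f=|c-c(0)|$ gives $\bE|c(\cN)-c(0)|\le CRV$. After $n=\lceil C\log V\rceil$ steps we have $\bE V_n\le C$. Applying the bound at that time improves it to $C(R+V)$. By the Markov property and the estimate $\bE\sum_{n\le\cN}V_n^2\le C(R+V)^2$,
\[
\bE|c(\cN)-c(\cN\wedge\sigma)|\le C\,\bE[R+V_\sigma;\,\sigma\le\cN]\le C(R+V)\,\bP(\sigma\le\cN)^{1/2}.
\]
Hence $sR\,\bP(\sigma\le\cN)\le\bE|c(\cN\wedge\sigma)-c(0)|\le C(R+V)$. Averaging over unstable manifolds gives \eqref{loc}.

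Fix $s$ so that $\bP(\sigma\le\cN)\le\frac12$ whenever $V\le R$. For such pairs, $\bE\min\{\lambda\sigma,1\}\ge\frac12$. Let $0=\sigma_0<\sigma_1<\cdots$ be the successive exit times. Since
\[
\sum_{\sigma_k<n}\min\{\lambda(\sigma_{k+1}-\sigma_k),1\}\le\lambda n+1,
\]
the expected number of $\sigma_k<n$ with $V_{\sigma_k}\le R$ is at most $2(\lambda n+1)$. The expected number of times $k<n$ with $V_k>R$ is at most $Cn/R^2$. Between two exit times the orbit visits at most $C$ squares.
\end{proof}

\begin{lem}\label{green}
For an orbit started from a standard pair $\ell$ with $c(0)$ in a square $Q$,
\begin{equation}\label{occ}
\bE\#\{n\ge0:c(n)\in Q\}\le C(R^2+V(\ell)).
\end{equation}
Moreover, there are $C_E<\infty$ and $\theta_E<1$, independent of the table, such that
\begin{equation}\label{ball}
\bE\big[V_n\,e^{-E\cdot(c(n)-c(0))/2}\big]\le C_E\theta_E^nV(\ell).
\end{equation}
\end{lem}

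\begin{proof}
Take $c(0)=0$, and let $Q'$ be any square, with centre $z'$. For $0<\lambda_1\le\eps^2$, put $g=1_{\{c\in Q'\}}$ and $u=\sum_n(1-\lambda_1)^ng\circ T^n$. Then $u\in L^2(\mu)$. So Lemma~\ref{weighted} applies with $\lambda_1$ in place of $\lambda$ and with $\phi(y)=-\delta\eps|y|$, where $0<\delta\le\frac12$.

The weight $w=e^{E\cdot y+\phi}$ satisfies $\hat E\cdot\nabla w\ge\eps w/2$. Integration by parts gives $\eps^2\int\bar a^2w\le16\int|\nabla\bar a|^2w$, and therefore $\eps Y\le CX$. For a small constant $\delta$ we conclude that
\[
X^2+\eps^2Y^2\le CR^2F_\infty^2\le CR^4w(z').
\]
Apply Lemma~\ref{holder} with $A^2=CR^4w(z')$, then Proposition~\ref{key}, and let $\lambda_1\to0$. We obtain
\begin{equation}\label{gr}
\bE\#\{n:c(n)\in Q'\}\le CR^2V(\ell)\exp\big(\tfrac12E\cdot z'-\tfrac12\delta\eps|z'|\big).
\end{equation}
Write $V=V(\ell)$. Using \eqref{gr} after $\lceil C\log V\rceil$ steps bounds the left side of \eqref{occ} by $C\log V+CR^2V^{C\eps}$. This is at most $C(R^2+V)$, as one sees by separating the cases $V\le R^4$ and $V>R^4$.

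Define a positive operator on functions of standard pairs by $(\mathcal PF)(\ell)=\ell(e^{-E\cdot\Delta/2}F(\ell_1))$. Summing \eqref{gr} over $Q'$ with weights $e^{-E\cdot z'/2}$ gives $\sum_n\mathcal P^n1\le C_EV$. By \eqref{growth}, $\mathcal P^{n_0}V\le\frac12V+C$ for a constant $n_0$. Together these give $\Psi:=\sum_n\mathcal P^nV\le C_EV$. Then $\mathcal P\Psi=\Psi-V\le(1-1/C_E)\Psi$, which implies \eqref{ball}.
\end{proof}

\begin{lem}\label{steer}
There are $\delta_1,p_1>0$ and $V_*\ge8C_2$ such that the following hold for every standard pair $\ell$ in $M_i$ with $V(\ell)\le V_*$.\\
{\rm(a)} If $f$ is a future function with values in $[0,1]$ and $|c_j-c_i|\le\delta_1R$, then $|\ell(\cR f)-\mu_j(\cR f)|\le\frac1{12}$.\\
{\rm(b)} Let $B\subset B(c_i,\delta_1R)$ be a disc of radius $\delta_1R/4$, and let $\cN'$ be an independent copy of $\cN$. With probability at least $p_1$, we have $c(\cN+\cN')\in B$ and $V_{\cN+\cN'}\le V_*$.
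\end{lem}

\begin{proof}
Take $c_i=0$, and put $m_l=\mu(M_l)$ and $k(j,l)=\mu_j(\cR1_{M_l})/m_l$. By \eqref{sym}, $k$ is symmetric. By \eqref{loc}, there is a set $\mathcal B$ of sites within $CR$ of the origin with $\sum_{l\in\mathcal B}k(i,l)m_l\ge\frac12$. On $\mathcal B$ the numbers $m_l$ are comparable to $1$. In $L^2(\mathcal B,m)$ we have
\[
\|k(i,\cdot)\|\ge\frac1{CR},\qquad\|k(i,\cdot)-k(j,\cdot)\|\le\frac{C\delta_1^\alpha}R\quad\text{for }|c_j|\le\delta_1R .
\]
The first bound is the Cauchy--Schwarz inequality. The second follows by duality from \eqref{resH}, applied to site functions supported in $\mathcal B$. For small $\delta_1$ we get $\sum_lk(i,l)k(l,j)m_l\ge1/(CR^2)$.

Put $f_l=\mu_l(\cR1_{\{c\in B\}})$. Summing the last bound over $c_j\in B$ gives $\mu_i(\cR f)\ge3p_1$, with $p_1>0$ depending only on $\delta_1$. Using the last inequality of \eqref{resH} twice, we obtain
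\[
\bP(c(\cN+\cN')\in B)\ge3p_1-C\eps^\alpha V(\ell).
\]
By \eqref{growth}, $\bE V_{\cN+\cN'}\le C(1+\lambda V(\ell))$. Choosing $V_*$ large and then $\eps_0$ small proves (b). Part (a) follows from \eqref{resH}, provided $\delta_1$ and $\eps_0$ were chosen small enough.
\end{proof}

\section{Proofs of main results}

A function of $(\omega,x)$ is \emph{stationary} if it is invariant under simultaneous translations by $\Gamma$. All objects constructed above are translation covariant, and they are jointly measurable, being determined by limits of finite pieces of orbits. Let $\mathcal C$ be a fundamental parallelogram of $\Gamma$. For stationary $F$, put
\[
\av F=\text{const}\cdot\E\sum_{c_i\in\mathcal C}e^{-E\cdot c_i}\int_{M_i}F\,\rmd\mu,\qquad\av1=1 .
\]
This probability measure depends on $E$ only through a density $1+O(\eps)$. Invariance of $\mu$, \eqref{sym} and invariance of $\P$ give
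\begin{equation}\label{mtp}
\av{e^{-E\cdot\Delta}F\circ T}=\av F,\qquad\av{e^{-E\cdot\Delta}F'(Tx,x)}=\av{F'(x,Tx)},
\end{equation}
where $F'$ is any stationary function of a pair of sites. Let $\cL$ be the Hilbert space of stationary functions of pairs $i\sim j$, with inner product $(F,F')=\E\sum_{c_i\in\mathcal C}\sum_{j\sim i}FF'$. Let $\cL_0$ be the closure in $\cL$ of the gradients of bounded stationary site functions.

Let $\lambda=KR^{-2}$ with $\eps\le1/R$. For a unit vector $p$, consider $u=\cR(p\cdot c)$, and write $a=p\cdot c+b$. Then $b$ and $\zeta$ are stationary, $\mu_i(\zeta)=0$, and
\begin{equation}\label{cor}
\Pi DU=\lambda'(b+\zeta).
\end{equation}
Apply Lemma~\ref{res} to $p\cdot(c-z)$, use \eqref{key2}, and take expectations in \eqref{resL2}. This gives
\begin{equation}\label{apriori}
|b|\le CR,\qquad|\nabla b|\le CR^{1-\alpha},\qquad\|\nabla a\|_{\cL}+\av{\zeta^2}\le C .
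\end{equation}
We define the \emph{flux}
\[
\sj=\tfrac12Da+\zeta\circ T,
\]
and the element $I\in\cL$ by $(F,I)=\av{F(x,Tx)\,\sj}$ for $F\in\cL$. For a bounded stationary site function $\beta$, \eqref{mtp} and \eqref{cor} give
\begin{equation}\label{div}
\av{(e^{-E\cdot\Delta}\beta\circ T-\beta)\,\sj}=-\av{\beta\,DU}=-\lambda'\av{\beta b}.
\end{equation}
We shall also use the following identity, valid for arbitrary functions $F$ and $\xi$:
\begin{equation}\label{alg}
F\,(\tfrac12F+\xi\circ T)=\tfrac12(F+D\xi)^2+\xi\,(F+D\xi)-\tfrac12D(\xi^2).
\end{equation}
The objects $a,b,\zeta,\sj,I$ are linear in $p$, so we may also regard them as vector valued.

\subsection{Proof of Theorem~\ref{qip}}
Here $E=0$. By \eqref{mtp}, $\av\cdot$ is an invariant probability measure for the dynamics modulo translations.

This measure is ergodic. Indeed, let $F$ be bounded, stationary and uniformly Lipschitz in $x$; such functions are dense in $L^2$. The upper limit of the Birkhoff averages of $F$ is an invariant future function. It agrees a.e.\ with the upper limit of the backward averages, which is constant on unstable manifolds. So Proposition~\ref{key} applies to it with $\lambda=0$ and $G=0$. It therefore depends only on $\omega$, and is constant by ergodicity of $\P$.

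\smallskip
{\bf Step 1. The martingale and its covariance.}
By \eqref{apriori}, along a sequence $\lambda\to0$ the vector-valued functions $\nabla a$ and $\zeta$ converge weakly to limits $\nabla a_*$ and $\zeta_*$. Here $a_*$ is a site function, defined up to an additive constant, with $\nabla a_*-\nabla c\in\cL_0$ componentwise. The fluxes $I$ converge weakly to the flux $I_*$ of the limit. Put $\Phi=a_*+\zeta_*$. Since $\lambda'(b+\zeta)\to0$ in $L^2$, \eqref{cor} and \eqref{div} give
\begin{equation}\label{harm}
\Pi D\Phi=0,\qquad I_*\perp\cL_0 .
\end{equation}

Let $\cJ_\lambda$ be the matrix with entries $(\nabla c^k,I^l)$, and let $\cJ$ be its limit. By \eqref{mtp}, $\av{\Delta\otimes(b+b\circ T)}=0$. Also, $\Delta\circ T^{-1}$ is constant on unstable manifolds. Therefore
\[
\cJ_\lambda=\av{\Delta\otimes(\tfrac12\Delta+(\cR c-c)\circ T)}=\tfrac12\av{\Delta\otimes\Delta}+\sum_{n\ge1}(1-\lambda)^n\av{\Delta\otimes\Delta\circ T^n}.
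\]
This matrix is symmetric by time reversal. Applying \eqref{alg} to $p\cdot Da_*$ and $p\cdot\zeta_*$, and using \eqref{harm}, we get
\[
\av{D\Phi\otimes D\Phi}=2\cJ .
\]

We check that $\cJ$ is positive definite. For $u=\cR(p\cdot c)$, equations \eqref{cor}, \eqref{div} and \eqref{alg} give
\begin{equation}\label{upper}
\tfrac12\av{|DU|^2}\le(\nabla a,I)\le p\cdot\cJ_\lambda p .
\end{equation}
Apply \eqref{key2} at a site $i$ to $u-p\cdot c_i$, and take expectations. By \eqref{apriori}, this yields $\|\nabla a\|_{\cL}^2\le C\av{|DU|^2}+C\lambda$. On the other hand, $\bar a(y)-p\cdot y$ is stationary, so $\nabla\bar a$ has mean $p$ on $\Omega\times\mathcal C$, and $\|\nabla a\|_{\cL}\ge1/C$. Thus $1/C\le p\cdot\cJ p\le C$.

\smallskip
{\bf Step 2. Sublinearity of the corrector.}
We show that almost surely
\begin{equation}\label{sub}
a_{*,j}=c_j+o(|c_j|)\qquad\text{as }|c_j|\to\infty .
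\end{equation}
By Mazur's lemma, there are convex combinations $u$ of the functions $\cR c$ for which $\nabla a$ and $\zeta$ converge strongly. They are future functions with $|Du|\le L$. Apply Proposition~\ref{key} to their components with $\lambda=0$, and pass to the limit. We find that the components of $\Phi$ satisfy \eqref{key2} with $\chi_j=L^2$.

By the ergodic theorem, $\sum_{|c_j|\le4R}G_j^2=O(R^2)$ almost surely. After subtracting from $\Phi$ the mean of $\bar a_*$ on $B(0,3R)$, the Poincar\'e inequality shows that Lemma~\ref{holder} applies with $\lambda'=h=0$ and $A=O(R)$. So the functions $y\mapsto(\bar a_*(Ry)-\bar a_*(0))/R$ are equicontinuous on the unit disc. By the ergodic theorem, their gradients converge weakly to the identity matrix. Hence they converge uniformly to $y$, which is \eqref{sub}.

\smallskip
{\bf Step 3. Conclusion.}
Fix a typical $\omega$. By \eqref{harm}, $\Phi\circ T^n$ is a square integrable martingale under $\mu_i$, for the filtration generated by $W^u(T^nx)$. By Birkhoff's theorem, the averages of the conditional covariances $\Pi(D\Phi\otimes D\Phi)\circ T^n$ converge a.e.\ to $2\cJ$. The same theorem, applied to $\Pi(|D\Phi|^21_{\{|D\Phi|>k\}})$ for each integer $k$, gives the conditional Lindeberg condition. So the martingale satisfies the invariance principle with covariance $2\cJ$ \cite{H82}.

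The argument applies from time $k$ on if $\mu_i$ is multiplied by a bounded density which is a function of $W^u(T^kx)$. Such densities are dense in $L^1$, so the conclusion holds for every absolutely continuous initial distribution.

Since $\av{|\zeta_*|^2}<\infty$, we have $\zeta_*\circ T^n=o(\sqrt n)$ a.e. Together with \eqref{sub}, this transfers the invariance principle to $c\circ T^n$. Finally, the $n$th collision occurs at time $n\bar\tau+o(n)$, where $\bar\tau=\av\tau$. The theorem follows, with
\begin{equation}\label{Sigma}
\Sigma=2\cJ/\bar\tau .
\end{equation}
\qed

\subsection{Proof of Theorem~\ref{main}}
We keep the zero-field quantities $\cJ$, $I_*$ and $\bar\tau$. From now on, $R=1/\eps$, and $K$ is enlarged so that $K>\|\cJ\|$.

\smallskip
{\bf Step 1. Existence of the steady velocity.}
In this step $E\neq0$ is fixed, and constants may depend on $E$ and on the ensemble. Let $S_n$ be the Birkhoff sum of $\tau$ or of a component of $\Delta$. The flight time is a Lipschitz function of the endpoints of the flight. Hence $S_n$ varies by at most $C$ on stable manifolds and on atoms of $\cF_n$.

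\begin{lem}\label{lln}
There is a constant $v$ such that $S_n/n\to v$ for $\P$-a.e.\ $\omega$ and a.e.\ $x$.
\end{lem}

\begin{proof}
Choose $L'$ so that the labels within $L'$ of any point determine the scatterers within $2L$ of it. A \emph{state} $\mathfrak s$ consists of a level $t$, the labels $\omega_z$ with $\hat E\cdot z\le t$, and a pair $\ell$ on a scatterer with $\hat E\cdot c\le t-L'$ which is standard for every choice of the other labels. Choose the other labels independently, choose $x$ according to $\ell$, and let $\bE_{\mathfrak s}$ denote expectation over both choices. The state $\mathfrak s_n$ at time $n$ has pair $\ell_n$ and level $\max\{t,\max_{k\le n}\hat E\cdot c(k)+L'\}$. The labels above this level have not been used, so $(\mathfrak s_n)$ is a Markov chain. Put
\[
Z(\mathfrak s)=V(\ell)\,e^{\eps(t-\hat E\cdot c)/2},\qquad Z_n=Z(\mathfrak s_n).
\]
Bounding the maximum by a sum, and using \eqref{ball} and \eqref{growth}, we get
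\begin{equation}\label{Z}
\bE_{\mathfrak s}Z_n\le C\theta_E^nZ(\mathfrak s)+C\sum_{k\le n}\theta_E^{n-k}\bE_{\mathfrak s}V_k\le C\theta_1^nZ(\mathfrak s)+C
\end{equation}
for some $\theta_1<1$.

We first find the extreme velocities. Below, $o(N)$ denotes a term which, divided by $N$, tends to $0$ almost surely, and also in $L^1$ uniformly over initial states with $Z$ bounded. By \eqref{Z}, for some $n_0$,
\[
\bE(Z_{m+n_0}^{1/2}\,|\,\mathfrak s_m)\le\tfrac12Z_m^{1/2}+C,
\]
and $Z_m^{1/2}$ is bounded in $L^2$. Summing over $m$ and using the law of large numbers for martingales gives $\sum_{m<N}Z_m^{1/2}\le CN+o(N)$. Similarly, for fixed $n$,
\[
\Big|S_N-\frac1n\sum_{m<N}\bE_{\mathfrak s_m}S_n\Big|\le\frac{CN}n+o(N).
\]
Let $v^+_{n,k}$ be the supremum of $\bE_{\mathfrak s}S_n/n$ over states with $Z\le k$, for large $k$. The last two estimates give
\[
S_N\le\big(v^+_{n,k}+C_3(n^{-1}+k^{-1/2})\big)N+o(N).
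\]
Let $v^+$ be the infimum of the coefficient of $N$ over $n$ and $k$. Define $v^-$ in the same way from below. From every state we then have
\begin{equation}\label{pm}
v^-N-o(N)\le S_N\le v^+N+o(N).
\end{equation}
Each $M_i$ is foliated by straight segments, so it suffices to prove that $v^+=v^-$.

By the definition of $v^+$, for all $k,N$ there is a state with $Z\le k$ and $\bE_{\mathfrak s}S_N/N\ge v^+-2C_3(N^{-1}+k^{-1/2})$. By \eqref{pm}, it satisfies $\bE_{\mathfrak s}|S_N/N-v^+|\le Ck^{-1/2}$ when $N$ is large in terms of $k$. After a number of steps depending only on $k$, we have $Z\le C$ and $V\le V_*$ with probability at least $\frac12$, by \eqref{Z} and \eqref{growth}. The same reasoning applies to $v^-$. So for every $\delta>0$ and all large $N$ there are states $\mathfrak s^\pm$ with
\begin{equation}\label{extreme}
Z(\mathfrak s^\pm)\le C,\qquad V\le V_*,\qquad\bE_{\mathfrak s^\pm}|S_N/N-v^\pm|\le\delta,
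\end{equation}
where $C$ does not depend on $\delta$.

Suppose that $v^+-v^-=4\eta>0$, and let $v$ be the midpoint. Translate both states by lattice vectors so that their pairs are near the origin. Their levels are then at most a constant $t_0$. Complete them to random configurations $\omega^\pm$, using the same labels above $t_0$. Let $j$ be a site near $r\hat E$, where $r$ is a large constant. By \eqref{ball}, with $\mu_j$-probability at least $\frac34$ the orbit stays above the level $t_0+L'$ forever. Such an orbit is the same in both tables. Hence either $\mu_j(S_N\le vN)\ge\frac38$ in $\omega^+$, or $\mu_j(S_N\ge vN)\ge\frac38$ in $\omega^-$.

Consider the first case, and work in $\omega^+$. Let $f(x)$ be the indicator of the event that $S_N\le(v+\eta/2)N$ at the midpoint of $W^s(x)$. For large $N$ we have $\mu_j(\cR f)\ge\frac13$. By Lemma~\ref{steer}(a), $\ell(\cR f)\ge\frac14$ for every pair $\ell$ within $\delta_1R$ of $c_j$ with $V(\ell)\le V_*$. By a bounded number of applications of Lemma~\ref{steer}(b), the pair of $\mathfrak s^+$ has such a descendant within time $C$ with probability at least $1/C$. So, for large $N$, it gives probability at least $1/C$ to $\{S_N\le(v^+-\eta)N\}$. In the second case, the pair of $\mathfrak s^-$ likewise gives probability at least $1/C$ to $\{S_N\ge(v^-+\eta)N\}$ in $\omega^-$.

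These constants do not depend on $\delta$, $N$ or the labels. Averaging over the labels, we obtain $\eta/C\le2\delta$ from \eqref{extreme}. For small $\delta$ this is a contradiction.
\end{proof}

Let $v_\Delta(E)$ and $v_\tau(E)>0$ be the limits for $\Delta$ and $\tau$. Then $q(t)/t\to J(E):=v_\Delta(E)/v_\tau(E)$ almost surely. By \eqref{ball} and the Borel--Cantelli lemma, $E\cdot J(E)>0$. This proves part (1).

\smallskip
{\bf Step 2. The mean displacement on the time scale $\eps^{-2}$.}

\begin{lem}\label{homog}
Let $u=\cR(p\cdot c)$, with $\lambda=K\eps^2$. Then $\av{(\lambda'b/\eps-p\cdot\cJ\hat E)^2}\to0$ as $E\to0$.
\end{lem}

\begin{proof}
Take any sequence $E\to0$. We pass to subsequences so that $\hat E\to\mathbf n$ and all bounded quantities below converge, weakly in the case of functions. Put $\varrho=\eps(b-\av b)$. By \eqref{apriori}, $\varrho$ is bounded and $\nabla\varrho\to0$ uniformly. Taking $\beta=1$ and $\beta=\varrho$ in \eqref{div}, and dividing by $\eps$, we get
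\begin{align}
\lambda'\av b/\eps&=\av{(\mathbf n\cdot\Delta)\,\sj}+o(1),\label{b1}\\
\av{Db\;\sj}&=\av{\varrho\,(\mathbf n\cdot\Delta)\,\sj}-K\av{\varrho^2}+o(1).\label{b2}
\end{align}
Let $P'$ be either $\varrho\mathbf n$ or $t\mathbf n$ with $t\in\R$, and let $P=p+P'$. We claim that
\begin{equation}\label{minty}
\lim\Big(\av{Db\;\sj}-\av{(P'\cdot\Delta)\,\sj}+\av{P'\cdot\cJ P}\Big)\ge0 .
\end{equation}

The claim implies the lemma. Indeed, for $P'=\varrho\mathbf n$, \eqref{b2} and $\av\varrho=0$ turn \eqref{minty} into $(\mathbf n\cdot\cJ\mathbf n-K)\lim\av{\varrho^2}\ge0$. Hence $\av{\varrho^2}\to0$, and then $\av{Db\;\sj}\to0$ by \eqref{b2}. Taking $P'=t\mathbf n$ and letting $t\to0$ from both sides gives $\av{(\mathbf n\cdot\Delta)\,\sj}\to\mathbf n\cdot\cJ p$. The lemma now follows from \eqref{b1} and $\av{\varrho^2}\to0$.

To prove \eqref{minty}, fix a term $\tilde\lambda$ of the sequence used to define $\cJ$. We mark with a tilde the vector-valued objects associated with $\cR c$ for the field $E$ and the parameter $\tilde\lambda$. They satisfy \eqref{apriori} with $R$ replaced by $(K/\tilde\lambda)^{1/2}$. As $E\to0$, the function $\tilde u-c$ converges boundedly a.e.\ to its zero-field counterpart. Since $TM_i\cap M_j$ is a union of unstable manifolds, $\tilde\zeta$ may be replaced by $\tilde u-\tilde a$ in the definition of $\tilde I$. Therefore $\nabla\tilde a$ and $\tilde I$ converge \emph{strongly} in $\cL$ to their zero-field counterparts.

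Apply \eqref{alg} to $F=Da-P\cdot D\tilde a$ and $\xi=\zeta-P\cdot\tilde\zeta$. Since $\nabla P\to0$ uniformly, we have, up to errors tending to $0$ in $L^2$,
\[
\tfrac12F+\xi\circ T=\sj-P\cdot\tilde\sj,\qquad F+D\xi=DU-P\cdot D\tilde U .
\]
By \eqref{mtp}, $\av{D(\xi^2)}=O(\eps)$. Moreover, $\Pi\xi=\xi$ and $\mu_i(\xi)=0$, so \eqref{cor} gives $|\av{\xi(F+D\xi)}|\le C\tilde\lambda+o(1)$. Hence
\begin{equation}\label{mono}
\lim\av{(Da-P\cdot D\tilde a)(\sj-P\cdot\tilde\sj)}\ge-C\tilde\lambda .
\end{equation}
We evaluate the three products which involve a tilde.

First, \eqref{div} with $\beta=P\cdot\tilde b$ gives $\av{D(P\cdot\tilde b)\,\sj}\to0$. So
\[
\av{(P\cdot D\tilde a)\,\sj}=\av{(P\cdot\Delta)\,\sj}+o(1).
\]

Second, the weak limit of any polynomial in $\varrho$ is a stationary site function with zero gradient, hence a constant. Also, $\varrho\nabla b-\nabla(\varrho^2/2\eps)=-\frac12\nabla\varrho\,\nabla b\to0$ in $\cL$. So the weak limit of $P_k\nabla a$ belongs to $(\lim\av{P_k})\,p\cdot\nabla c+\cL_0$, and it does not depend on $\tilde\lambda$. By \eqref{harm},
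\[
\lim_{\tilde\lambda\to0}\ \lim_{E\to0}\av{Da\,(P\cdot\tilde\sj)}
=\lim_{\tilde\lambda\to0}\ \lim_{E\to0}\sum_k(P_k\nabla a,\tilde I^k)=\lim\av{p\cdot\cJ P}.
\]

Third, the products $P_kP_l$ converge weakly to constants, which form a nonnegative definite matrix. By \eqref{upper},
\[
\lim\av{(P\cdot D\tilde a)(P\cdot\tilde\sj)}=\lim\sum_{k,l}(P_kP_l\nabla\tilde a^k,\tilde I^l)\le\lim\av{P\cdot\cJ_{\tilde\lambda}P}.
\]
Substituting these three relations in \eqref{mono} and letting $\tilde\lambda\to0$ gives \eqref{minty}.
\end{proof}

{\bf Step 3. From the time scale $\eps^{-2}$ to infinite time.}
Let $f$ be either a component of $\Delta/\eps-\cJ\hat E$ or the function $\tau-\bar\tau$. By \eqref{Sigma}, it remains to show that the almost sure time average of $f$, which exists by Lemma~\ref{lln}, tends to $0$ with $E$. Put $y_i=\mu_i(\cR f)$.

\begin{lem}\label{y}
{\rm(a)} $|y_i|\le C$ and $|y_i-y_j|\le C(\eps|c_i-c_j|)^\alpha$. Also $|\ell(\cR f)-y_i|\le C\eps^\alpha V(\ell)$ for every standard pair $\ell$ in $M_i$.\\
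{\rm(b)} $\av{y^2}\to0$ as $E\to0$.\\
{\rm(c)} For $s\ge1$ there are numbers $y_i^s$, determined by the scatterers within $2sR$ of $c_i$, such that $|y_i-y_i^s|\le Cs^{-1/2}$.
\end{lem}

\begin{proof}
For the displacement, $\cR\Delta=\lambda'(\cR c-c)$. So (a) follows from Lemma~\ref{res}, and (b) is Lemma~\ref{homog}.

For $f=\tau-\bar\tau$, let $f_m(x)$ be the value of $\frac1m\sum_{k<m}f\circ T^k$ at the midpoint of $W^s(x)$. This is a bounded stationary future function, and $|\cR f-\cR f_m|\le C(1/m+\lambda m)$. Taking $m=\lceil R\rceil$, we obtain (a) from \eqref{resH}. For fixed $m$, taking expectations in \eqref{resL2} gives
\[
\av{y^2}\le C\big(\av{f_m^2}+\lambda+(1/m+\lambda m)^2\big).
\]
Let $E\to0$ and then $m\to\infty$. Ergodicity at zero field gives (b).

In both cases, (c) follows from \eqref{loc} by stopping the orbit at time $\sigma$.
\end{proof}

Fix $\delta>0$, and choose $s$ so that $|y_i-y_i^s|\le\delta/2$. Call a square \emph{bad} if it contains a centroid $c_i$ with $|y_i^s|>\delta$. By Lemma~\ref{y}(a), within distance $R$ of a bad square there are at least $\delta^{2/\alpha}R^2/C$ sites with $|y_j|>\delta/4$. By Lemma~\ref{y}(b), each square is therefore bad with probability at most some $\pi_E$, where $\pi_E\to0$ as $E\to0$. For small $\eps$, the events that given squares are bad are independent if the squares are more than $CsR$ apart.

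Regard squares with a common vertex as adjacent. There are at most $C^k$ connected sets of $k$ squares containing a given square. Each contains $\delta k$ or more bad squares with probability at most $2^k\pi_E^{\delta k/(Cs^2)}$. So, for small $\eps$ and a.e.\ $\omega$, every such set contains at most $\delta k+C_\omega$ bad squares.

Fix such an $\omega$, for which Lemma~\ref{lln} also holds, and start the orbit from some $\mu_i$. The squares visited before time $n$ form a connected set. By Lemma~\ref{exit}, its size $k_n$ satisfies $\bE k_n\le C(1+n/R^2)$. Apply \eqref{occ} at the first visit to each bad square. By the Cauchy--Schwarz inequality, the expected time spent in bad squares before time $n$ is at most
\[
CR^2(\delta\,\bE k_n+C_\omega)+C\Big(\bE k_n\cdot\bE\sum_{k<n}V_k^2\Big)^{1/2}\le C(\delta+\eps)n+o(n).
\]
Outside bad squares we have $|y|\le2\delta$. By Lemma~\ref{y}(a),
\[
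\limsup_{n\to\infty}\frac1n\Big|\bE\sum_{k<n}(\cR f)\circ T^k\Big|
=\limsup_{n\to\infty}\frac1n\Big|\bE\sum_{k<n}\ell_k(\cR f)\Big|\le C(\delta+\eps^\alpha).
\]
For fixed $E$, the Birkhoff sums of $f-\cR f$ are bounded. So the time average of $f$ is at most $C(\delta+\eps^\alpha)$ in absolute value. Since $\delta$ is arbitrary,
\[
v_\Delta(E)=\cJ E+o(\eps),\qquad v_\tau(E)=\bar\tau+o(1).
\]
By \eqref{Sigma}, $J(E)=\frac12\Sigma E+o(|E|)$. \qed

\section{Examples}

We finish with some gases to which the theorems apply. In each case only (P1)--(P3) have to be checked.

\begin{exam}[randomly displaced discs]
Let $\Gamma$ be the triangular lattice with unit spacing. Place a disc of radius $0.47$ at $z+\omega_z$ for each $z\in\Gamma$, where the $\omega_z$ are i.i.d.\ with an arbitrary law on $\{|\omega_z|\le0.02\}$. The discs are at least $0.02$ apart. Each contains the disc of radius $0.45$ about $z$. The periodic gas with radius $0.44>\sqrt3/4$ has finite horizon, so (P3) holds. Theorems~\ref{qip} and~\ref{main} both apply.
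\end{exam}

\begin{exam}[random impurities]
Start from a periodic table. In each cell, independently, add a random family of scatterers, possibly empty. Their number, shapes and positions may have any law, subject to (P1) and to a fixed positive distance from each other, from the periodic scatterers and from the boundary of the cell. Property (P3) is inherited from the periodic table, so both theorems apply. The concentration of impurities is arbitrary. This example and the previous one are of the type introduced in \cite{L06}.
\end{exam}

\begin{exam}[ergodic modulation]
In the first example, take $\omega_z=F(\sigma_z\omega)$, where $\sigma$ is any ergodic action of $\Gamma$ and $F$ is measurable with $|F|\le0.02$. Rotations of a torus give quasiperiodic gases. Theorem~\ref{qip} applies without any mixing assumption on $\sigma$. So does Lemma~\ref{homog}, which is the Einstein relation on the time scale $|E|^{-2}$. Independence was used only in Steps~1 and~3 of Section~6.2, and we do not know whether Theorem~\ref{main} holds for every ergodic gas.
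\end{exam}

\end{document}
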